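# The spectra of positive and eventually positive operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which compact sets are spectra of positive operators on Banach lattices. Apart from conjugation symmetry and cyclicity of the peripheral spectrum there is exactly one further restriction: unless the spectrum contains the whole spectral circle, it touches that circle to at most second order. Uniformly eventually positive operators have exactly the same spectra. Our construction also gives a stochastic matrix $T\ne I$ with spectrum $\{1\}$, which answers the Huijsmans–de Pagter problem negatively. Finally, we prove that the boundary spectrum of the generator of every positive, or uniformly eventually positive, $C_0$-semigroup is cyclic. No growth assumptions are made.

## 1. Introduction

Perron–Frobenius theory asks what positivity forces on the spectrum. Write $\mathbb T$ for the unit circle, $\mathbb D$ for the open unit disc, and $R(z,T)=(z-T)^{-1}$.

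### Previous results

Let $T$ be a positive operator on a complex Banach lattice with spectral radius $r(T)=1$. Classically, $\sigma(T)$ contains $1$ and is invariant under conjugation. Lotz [Lo] and Krieger [Kr] showed under growth conditions that the peripheral spectrum $\sigma(T)\cap\mathbb T$ is *cyclic*, meaning that it contains all integer powers of its elements. See [G2] for the later history. Dobrick [Do] recently proved cyclicity for all positive operators. This leaves the question whether there are other restrictions on $\sigma(T)$. For finite nonnegative matrices, the possible nonzero spectra were determined by Boyle and Handelman [BH].

Glück [G1] began the corresponding theory for eventually positive operators. An operator is *uniformly eventually positive* if $T^n\ge0$ for all large $n$. It is *individually eventually positive* if, for each $x\ge0$, we have $T^nx\ge0$ for all large $n$. Glück proved cyclicity in the uniform case when $T/r(T)$ is power bounded, and asked about the individual case.

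For $C_0$-semigroups, cyclicity of the boundary spectrum is known under growth conditions. See [Na, Theorem C-III.2.10] for positive semigroups and [Ar] for eventually positive ones.

In 1992 Huijsmans and de Pagter asked whether a positive operator with $\sigma(T)=\{1\}$ must satisfy $T\ge I$; see [BG] for the history. The answer is yes for lattice homomorphisms [SWA], under growth conditions on $T^{-n}$ [Zh], and when $n\|(T-I)^n\|^{1/n}\to0$ [Dr]. The known counterexamples are on ordered spaces that are not lattices [BG].

### New results

A *stochastic matrix* is a nonnegative matrix with all row sums $1$. We regard it as an operator on row vectors in $\ell^1$.

**Theorem A.** *Let $K\subset\mathbb C$ be compact with $\max_{z\in K}|z|=1$, let $\Gamma=K\cap\mathbb T$, and let $1\le p\le\infty$. The following are equivalent.*

1. *$K$ is the spectrum of a uniformly eventually positive operator on some complex Banach lattice.*
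2. *$K$ is the spectrum of a positive operator on some complex Banach lattice.*
3. *$K$ is the spectrum of a positive operator on $\ell^p$.*
4. *$K$ is the spectrum of a countably infinite stochastic matrix.*
5. *$K$ is invariant under conjugation, and either $\Gamma=\mathbb T$, or $\Gamma$ is a finite union of finite subgroups of $\mathbb T$ and, for some $c>0$,*
$$1-|z|\ \ge\ c\,\operatorname{dist}(z,\Gamma)^2\qquad(z\in K).\tag{P}$$

For example, $\{1,z,\bar z\}$ is the spectrum of a positive operator for every $z\in\mathbb D$. For $a>0$, the set $\{1\}\cup\{(1-n^{-a})e^{\pm i/n}:n\ge1\}$ is such a spectrum if and only if $a\le2$.

The new assertions in Theorem A are the necessity of (P), cyclicity for uniformly eventually positive operators without power boundedness, and the converse.

**Theorem B.** *For every $\varepsilon>0$ there is an infinite stochastic matrix $T$ with strictly positive entries such that $\sigma(T)=\{1\}$, $T-I$ is compact, and $T_{11}<\varepsilon$. Moreover, on every $\ell^p$, $1\le p\le\infty$, there is a positive operator with spectrum $\{1\}$ that does not dominate $I$.*

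**Theorem C.** *Let $A$ generate a $C_0$-semigroup on a complex Banach lattice, with $e^{tA}\ge0$ for all large $t$ and spectral bound $s(A)>-\infty$. If $\beta\in\mathbb R$ and $s(A)+i\beta\in\sigma(A)$, then $s(A)+ik\beta\in\sigma(A)$ for all $k\in\mathbb Z$.*

Example 2.2 shows that cyclicity fails for individually eventually positive operators, even power bounded ones.

Section 2 proves the restrictions on the spectrum. Sections 3–6 are independent of it and contain the constructions. We use standard facts on Banach lattices and ultrapowers from [Sc]. We also use Vesentini's theorem [Au, Theorem 3.4.7]: if $F$ is holomorphic with values in a Banach algebra, then $r\circ F$ is subharmonic.

## 2. Restrictions on the spectrum

The next proposition builds on Dobrick's argument [Do], which twists the operator by the signum of an eigenvector, passes to damped minorants, and applies Vesentini's theorem. We make the argument quantitative, so that it reaches points inside the disc, and we apply it to a whole family of operators at once. Let $w$ denote the identity function on $\mathbb T$.

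**Proposition 2.1.** *Let $E$ be a complex Banach lattice and let $\Phi:C(\mathbb T)\to\mathcal L(E)$ be linear, with $\Phi(f)\ge0$ whenever $f\ge0$. Put $S_j=\Phi(w^j)$. Suppose that $r(S_0)\le1$, that $\rho\in[0,1]$ is an approximate eigenvalue of $S_1$, and that $1\notin\sigma(S_k)$ for some integer $k\neq0$. If $L,M\ge1$ satisfy $\|S_0\|\le L$ and $\|R(1,S_k)\|\le M$, then*
$$1-\rho\ \ge\ \frac1{1024\pi\,k^2M^5L^3}.$$

*Proof.* Every map with the stated positivity property is bounded and satisfies
$$|\Phi(f)x|\le\Phi(|f|)|x|.\tag{2.1}$$
To see the inequality, approximate $f$ by $\sum f(w_j)\varphi_j$, where $(\varphi_j)$ is a fine partition of unity.

Passing to the bidual of an ultrapower preserves positivity, norms and spectra. So we may assume that $E$ is Dedekind complete and that $S_1x=\rho x$ for some $x\ne0$. Put $u=|x|$ and fix $\eta\in(0,\frac12]$.

*Step 1: twisting.* The principal ideal $E_u$ is a space $C(X)$ with $X$ extremally disconnected, and $x$ corresponds to a unimodular function. Approximate this function by a step function. This gives finitely many disjoint band projections $P_a$ with sum $I$, and numbers $v_a\in\mathbb T$, such that $V=\sum v_aP_a$ satisfies $|x-Vu|\le\eta u$. Note that $V$ is invertible and preserves moduli. Define
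$$\Psi(f)=\sum_{a,b}P_a\,\Phi\big(f(\bar v_av_b\,\cdot\,)\big)\,P_b .$$
Then $\Psi$ has the same positivity property as $\Phi$, so it satisfies (2.1). Also $\Psi(w^j)=V^{-j}S_jV^j$. We have $S_0u\ge|S_1x|=\rho u$ and
$$|\Psi(w)u-\rho u|=|S_1(Vu-x)+\rho(x-Vu)|\le\eta S_0u+\eta\rho u.$$
Put
$$f=\frac{1+\eta+\operatorname{Re}w}{2+\eta},\qquad \rho_\eta=\rho\,\frac{2-\eta}{2+\eta}.$$
Taking real parts above gives $\Psi(f)u\ge\rho_\eta u$. Hence $r(\Psi(f))\ge\rho_\eta$.

*Step 2: damping.* Let $s=16k^2M^2L^2$ and $g=f^s$. Since $0<f\le e^{-|1-w|^2/5}$,
$$g\,|1-w^k|\le|k|\sup_{t\ge0}te^{-st^2/5}\le\frac{|k|}{\sqrt s}=\frac1{4ML}.\tag{2.2}$$
Apply the three lines theorem to $\zeta\mapsto\Psi(f^\zeta)^n$ on $0\le\operatorname{Re}\zeta\le s$. By (2.1) it gives
$$\|\Psi(f)^n\|\le\|S_0^n\|^{1-1/s}\,\|\Psi(g)^n\|^{1/s}.$$
Therefore
$$r(\Psi(g))\ge\rho_\eta^s\ge1-s(1-\rho_\eta).\tag{2.3}$$

*Step 3: subharmonicity.* Let $F(\zeta)=\Psi\big(g+\zeta(1-g)w^k\big)$. By (2.1), $r(F(\zeta))\le r(S_0)\le1$ for $|\zeta|\le1$.

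If $|\varphi|\le1/(4ML)$, then (2.2) gives $\|F(e^{i\varphi})-V^{-k}S_kV^k\|\le1/(2M)$. Every $z\in\sigma(F(e^{i\varphi}))$ then satisfies $|z|\le1$ and $|1-z|\ge1/(2M)$, and hence $|1+z|\le2-1/(16M^2)$.

Since $F(0)=\Psi(g)$ is positive, its spectral radius lies in its spectrum. Vesentini's theorem yields
$$1+r(\Psi(g))=r(I+F(0))\le\frac1{2\pi}\int_{-\pi}^{\pi}r(I+F(e^{i\varphi}))\,d\varphi\le2-\frac1{64\pi M^3L}.$$
Combine this with (2.3) and let $\eta\to0$. ∎

### Proof of Theorem A, (1) ⇒ (5)

Let $K=\sigma(T)$, where $T^j\ge0$ for all $j\ge n\ge1$.

The operator $\bar Tx=\overline{T\bar x}$ has the conjugate spectrum, and $\bar T^j=T^j$ for $j\ge n$. If $z\ne0$ and $z\notin\sigma(\bar T)$, then
$$\sum_{j<n}z^{-j-1}T^j+z^{-n}\bar T^nR(z,\bar T)$$
is the inverse of $z-T$. So $K$ is invariant under conjugation.

Put $b(z)=(z^n+z^{n+1})/2$. On $\overline{\mathbb D}$ we have $|b|\le1$, and $b(z)=1$ only for $z=1$. For $\omega\in\mathbb T$ define
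$$\Phi(f)=\tfrac12\big(f(\bar\omega^n)T^n+f(\bar\omega^{n+1})T^{n+1}\big).$$
Then $S_k=b(\bar\omega^kT)$ and $r(S_0)\le1$. If $\Delta\subset\mathbb T\setminus K$ is compact, the resolvents $R(1,b(\bar\xi T))$, $\xi\in\Delta$, exist and are uniformly bounded.

Suppose $t\omega\in K$ with $0<t\le1$, and let $t'\ge t$ be maximal with $t'\omega\in K$. The boundary point $t'\omega$ is an approximate eigenvalue of $T$. So $b(t')$ is an approximate eigenvalue of $S_1$, and $1-b(t')\le(n+1)(1-t)$. Proposition 2.1 gives a constant $c_\Delta>0$, depending only on $T$ and $\Delta$, such that
$$t\omega\in K,\quad k\ne0,\quad\omega^k\in\Delta\qquad\Longrightarrow\qquad1-t\ge c_\Delta/k^2.\tag{2.4}$$

Taking $t=1$ shows that $\Gamma$ is closed under nonzero powers. Being closed and nonempty, it also contains $1$. Thus $\Gamma$ is a union of groups.

Suppose $\Gamma\ne\mathbb T$, and let $\Delta\subset\mathbb T\setminus K$ be a closed arc of length $\ell>0$. A subgroup that misses $\Delta$ has order at most $2\pi/\ell$. So $\Gamma$ is a finite union of finite groups. Let $q$ be a common multiple of their orders.

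Let $z=t\zeta e^{i\varphi}\in K$ with $t>0$, $\zeta\in\Gamma$ and $0<|\varphi|<\ell/q$. There is a positive multiple $k$ of $q$ with $k|\varphi|\le2\pi$ and $e^{ik\varphi}\in\Delta$. By (2.4),
$$1-t\ge c_\Delta\varphi^2/(4\pi^2),$$
and this also holds for $\varphi=0$. Since $|z-\zeta|\le1-t+|\varphi|$, we get (P) near $\Gamma$. On the rest of $K$ it follows from compactness. ∎

### Proof of Theorem C

Assume $s(A)=0$, and let $e^{tA}\ge0$ for $t\ge\tau$. Fix $a>0$ larger than the growth bound and define the strong integral
$$\Phi(f)=a\int_\tau^\infty f(e^{-i\beta t})\,e^{-a(t-\tau)}e^{tA}\,dt .$$
Then $S_k=ae^{-ik\beta\tau}e^{\tau A}R(a+ik\beta,A)$. Put $\phi(z)=ae^{\tau z}/(a-z)$. On $\operatorname{Re}z\le0$ we have $|\phi|\le1$, with equality only at $0$. We claim that
$$\sigma(S_k)\setminus\{0\}\subset\phi\big(\sigma(A)-ik\beta\big).\tag{2.5}$$

Write $b=a+ik\beta$ and $R=R(b,A)$. Take a maximal commutative subalgebra containing $R$ and the semigroup. Every nonzero spectral value of $S_k$ equals $\chi(S_k)$ for a character $\chi$ with $\chi(R)\neq0$. Then $\chi(R)=1/(b-\lambda)$ for some $\lambda\in\sigma(A)$. The map $t\mapsto e^{tA}R^2$ is norm differentiable with derivative $e^{tA}(bR^2-R)$. Applying $\chi$ and solving the scalar equation gives $\chi(e^{tA})=e^{t\lambda}$. This proves (2.5). In particular, $r(S_0)\le1$.

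The boundary point $i\beta$ is an approximate eigenvalue of $A$. For a corresponding sequence of unit vectors, $e^{tA}x_n-e^{i\beta t}x_n\to0$ for every $t$. By dominated convergence, $1$ is an approximate eigenvalue of $S_1$.

Proposition 2.1 with $\rho=1$ now forces $1\in\sigma(S_k)$ for all $k\ne0$. This also holds for $k=0$, because $S_0\ge0$ and $r(S_0)\ge r(S_1)\ge1$. By (2.5), $ik\beta\in\sigma(A)$. ∎

**Example 2.2.** Let $E$ be the Banach lattice of convergent sequences, and let $m(x)=\sum_{n\ge1}2^{-n}x_n$. Then $E=\mathbb C\mathbf 1\oplus\ker m$. The map $x\mapsto x-(\lim x)\mathbf 1$ is a real isomorphism of $\ker m$ onto $c_0$. Let $T$ be the identity on $\mathbb C\mathbf 1$, and on $\ker m\cong c_0$ let it be
$$\bigoplus_{n\ge1}\Big(1-\frac1n\Big)\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
Then $T$ is real and power bounded, and $T^nx\to m(x)\mathbf 1$ in the supremum norm. Since $m(x)>0$ for $0\ne x\ge0$, the operator is individually eventually positive. Its peripheral spectrum $\{1,i,-i\}$ is not cyclic. This answers the question at the end of [G1, Section 7].

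## 3. Nilpotent matrices that are almost diagonal

From now on, matrices have finite or countable index sets and carry the norm $\|A\|=\sup_i\sum_j|A_{ij}|$. This is the operator norm on row vectors in $\ell^1$, and $\|A\otimes B\|=\|A\|\|B\|$. Moduli, conjugates and inequalities are entrywise. We write $A\gg0$ if all entries are strictly positive, and $\mathbf 1$ for the column of ones.

In Hilbert space, certain nonzero self-adjoint operators are norm limits of nilpotents [He]. We need a version of this phenomenon with entrywise control.

**Lemma 3.1.** *For each $\delta\in(0,1)$ there are a finite set $\Lambda$ with a distinguished element $o$, and real $\Lambda\times\Lambda$ matrices $D,Z,Z',Y$, with the following properties.*

1. *$D=\operatorname{diag}(d_i)$ with $0\le d_i\le1$ and $d_o=1$.*
2. *$Z$ is nilpotent, and $Z'=1\oplus Z''$ with $Z''$ nilpotent on $\Lambda\setminus\{o\}$.*
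3. *$Y\gg0$ has constant row sum $y<\delta$, and $|Z-D|\le Y$, $|Z'-D|\le Y$. In particular $\|Z\|\le2$.*
4. *The simple eigenvalue $\nu(s)$ of $Y+sZ$ with $\nu(0)=y$ satisfies $|\nu'(0)-1|<\delta$ and $|\nu''(0)|<\delta$.*

*Proof.* Put $\beta=\delta/3$. For large $n$ put $\alpha=1/(\beta n^2)$ and $e_n=n\alpha$, so that $e_n\to0$. For a square matrix $X$ define
$$\mathcal R_k(X)=\begin{pmatrix}X&\alpha I\\-\beta I&\big(1-\frac{k+1}n\big)I\end{pmatrix}.$$
If the only eigenvalue of $X$ is $1-\frac{k-1}n$, then the only eigenvalue of $\mathcal R_k(X)$ is $1-\frac kn$. Indeed, triangularising $X$ reduces this to the scalar case, where it follows from $\alpha\beta=n^{-2}$. Hence
$$Z=\mathcal R_n\cdots\mathcal R_1(1)$$
is nilpotent.

Index $Z$ by the subsets $F$ of $\{1,\dots,n\}$, where the indices added at step $k$ are the sets with maximum $k$. Put $o=\emptyset$, $\max\emptyset=0$ and $d_F=1-(\max F)/n$. Apart from zeros, row $F$ of $Z-D$ contains:

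- the entry $\alpha$ in each column $F\cup\{k\}$ with $k>\max F$;
- if $F\ne\emptyset$, the entry $-\beta$ in column $F\setminus\{\max F\}$ and the entry $-1/n$ on the diagonal.

To obtain $Z''$, delete row and column $\emptyset$ from $Z$, and add $1/n$ to the diagonal entry at each singleton. The result splits into blocks according to $k=\min F$. The $k$-th block is $\mathcal R_n\cdots\mathcal R_{k+1}(1-\frac kn)$, which is nilpotent. Also $|Z'-D|\le|Z-D|$.

Let $Y_0$ have off-diagonal entries $|Z_{FG}|$, increased by $\beta$ when $G=\emptyset$. Choose its diagonal so that all row sums equal $y_0=2\beta+e_n+1/n$. The diagonal entries are then at least $1/n$, so $Y_0\ge|Z-D|$. For large $n$ we have $y_0<\delta$.

Split off the index $o$ and write
$$Y_0-y_0I+sZ=\begin{pmatrix}s-e_n&u(s)\\v(s)&L+sZ_1\end{pmatrix}.$$
For $|s|\le1$ we have $\|u(s)\|\le2e_n$, $\|v(s)\|\le3\beta$ and $\|Z_1\|\le2$. The matrix $L+y_0I$ is nonnegative with row sums at most $y_0-\beta$, so $\|L^{-1}\|\le1/\beta$.

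Thus $\|(z-L-sZ_1)^{-1}\|\le2/\beta$ for $|s|\le\beta/8$ and $|z|\le\beta/4$. In this range the Schur complement
$$z-s+e_n-u(s)(z-L-sZ_1)^{-1}v(s)$$
differs from $z-s$ by at most $13e_n$. For large $n$, Rouché's theorem gives exactly one eigenvalue $z(s)$ in $|z|<\beta/4$. It is simple and holomorphic in $s$, with $z(0)=0$ and $|z(s)-s|\le13e_n$. Cauchy's estimates give (4) for $Y_0$ once $n$ is large.

Finally, add a small positive constant to every entry of $Y_0$ to obtain $Y$. The strict inequalities persist. ∎

## 4. Collapsing the spectrum

A *seed for $\mu\in\mathbb D$* is a triple $(A,U,\Pi)$ of commuting finite matrices such that:

- $A\gg0$ is stochastic;
- $U$ is a permutation matrix;
- $\Pi$ is a complex rank-one projection with $A\Pi=\mu\Pi$ and $\Pi\bar\Pi=0$.

We also allow *degenerate seeds*, in which $\Pi=0$. In both cases $H=\Pi+\bar\Pi$ is a real projection, and $\Pi\mathbf 1=0$.

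**Proposition 4.1.** *Let $(A,U,\Pi)$ be a possibly degenerate seed for $\mu$ on an index set $\Omega_0$, and let $\varepsilon>0$. There is a stochastic matrix $T\gg0$ on a countably infinite set $\Omega\supset\Omega_0$ with the following properties, where $\Pi$ and $H$ are extended by zero.*

1. *$T$ is within $\varepsilon$ of a direct sum of $A$ (on $\Omega_0$) and matrices of the form $U+d(A-U)$ with $0\le d\le1$.*
2. *$T-U_\infty$ is compact, where $U_\infty$ is a direct sum of copies of $U$.*
3. *$T\Pi=\Pi T=\mu\Pi$, and the restriction of $T$ to $\ker H$ has spectrum $\sigma(U)$.*

*Proof.* We construct seeds $(T_j,U_j,\Pi_j)$ for $\mu$ on finite sets $\Omega_j$. Along with them we construct stochastic matrices $B_j$ that commute with $T_j,U_j,\Pi_j$ and satisfy
$$(T_j-B_j)(I-H_j)\ \text{ is nilpotent},\qquad H_j=\Pi_j+\bar\Pi_j.\tag{4.1}$$
Start with the given seed and $B_0=T_0=A$.

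*The inductive step.* Drop the index $j$. By Perron's theorem, $P=\lim T^n\gg0$ is a stochastic rank-one projection. It commutes with $T,B,U,\Pi$, and
$$TP=BP=UP=P,\qquad\Pi P=0.$$
Choose $\kappa>0$ with
$$|(B-U)(I-H)|+|(B-U)H|\le\tfrac\kappa2P.$$
Apply Lemma 3.1 with a small $\delta$. Put $h=(1+\kappa y)^{-1}$ and $T^\circ=T+\kappa y\,TH$. For small $\delta$ the matrix $T^\circ$ is stochastic. Let $E_o$ be the matrix unit at $(o,o)$, and define
$$\begin{aligned}
\tilde T&=h\big[U\otimes I+(B-U)(I-H)\otimes Z+(B-U)H\otimes Z'+(T^\circ-B)\otimes E_o+\kappa P\otimes Y\big],\\
\tilde B&=h\big[U\otimes I+\kappa P\otimes Y\big],\qquad\tilde U=U\otimes I,\qquad\tilde\Pi=\Pi\otimes E_o .
\end{aligned}$$

*Positivity.* In the bracket defining $\tilde T$, replace $Z$ and $Z'$ by $D$. This changes the bracket entrywise by at most $\frac\kappa2P\otimes Y$, and turns its first four terms into the stochastic matrix
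$$T^\circ\oplus\bigoplus_{i\ne o}\big(U+d_i(B-U)\big).$$
Hence $\tilde T\gg0$. The three middle terms annihilate $\mathbf 1$, so $\tilde T$ and $\tilde B$ are stochastic.

*Commutation.* The four new matrices commute. This follows because $P$ annihilates $B-U$, $T^\circ-B$ and $\Pi$, while $(I-H)\Pi=0$ and $Z'E_o=E_oZ'=E_o$. Moreover,
$$\tilde T\tilde\Pi=hT^\circ\Pi\otimes E_o=\mu\tilde\Pi.$$

*Nilpotency.* Triangularise $T,B,U,H$ simultaneously. Then $(\tilde T-\tilde B)(I-H\otimes E_o)$ becomes block triangular. Let $b,u$ be the diagonal entries of $B,U$ at a given position. If $H$ has entry $0$ there, then $T^\circ$ has entry $b$ by (4.1), and the diagonal block is $h(b-u)Z$. If $H$ has entry $1$, the block is $h(b-u)(0\oplus Z'')$. All these blocks are nilpotent, so (4.1) persists.

Identify $\Omega_j$ with $\Omega_j\times\{o\}\subset\Omega_{j+1}=\Omega_j\times\Lambda$. Given any $\varepsilon_{j+1}>0$, a sufficiently small $\delta$ gives
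$$\Big\|T_{j+1}-\Big(T_j\oplus\bigoplus_{i\ne o}\big(U_j+d_i(B_j-U_j)\big)\Big)\Big\|\le\varepsilon_{j+1},\qquad\|B_{j+1}-U_{j+1}\|\le\varepsilon_{j+1}.\tag{4.2}$$
Choose these numbers so that $\sum\varepsilon_j<\varepsilon/2$, and so that $\varepsilon_{j+1}$ is at most $2^{-j-2}$ times the least entry of $T_0,\dots,T_j$.

*The limit.* Let $\Omega=\bigcup\Omega_j$, and let $U_\infty$ be the common extension of the $U_j$. Extend $T_j$ by $U_\infty$ outside $\Omega_j$. By (4.2), $\|T_{j+1}-T_j\|\le\varepsilon_j+\varepsilon_{j+1}$ for $j\ge1$. So $T_j$ converges in norm to a stochastic matrix $T$. The choice of the $\varepsilon_j$ gives $T\gg0$ and (1).

Each $T_j-U_\infty$ has finitely many nonzero entries, which gives (2). The identities $T\Pi=\Pi T=\mu\Pi$ pass to the limit.

By (2), the essential spectrum of $T|_{\ker H}$ is the finite set $\sigma(U)$. Any other spectral point of this restriction is therefore isolated. By continuity of Riesz projections, it would be a limit of spectral points of the $T_j|_{\ker H}$. By (4.1), those points lie in $\sigma(B_j)\cup\sigma(U)$. This set is within $\varepsilon_j$ of $\sigma(U)$, by (4.2) and because $B_j$ commutes with $U_j$. So there is no other spectral point. ∎

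The next lemma is a change-of-density argument in the spirit of Weis [We].

**Lemma 4.2.** *Let $T$ be an infinite stochastic matrix whose eigenvalues with bounded column eigenvectors are dense in $\sigma(T)$. Then there is a strictly positive summable weight $\pi$ such that, for all $1\le p\le\infty$, the matrix $T$ acts boundedly on column vectors in $\ell^p(\pi)$ with spectrum $\sigma(T)$.*

*Proof.* Cover $\mathbb C\setminus\sigma(T)$ by countably many discs $|z-z_j|<1/(2\|R_j\|)$, $j\ge1$, where $R_j=R(z_j,T)$. On the $j$-th disc,
$$|R(z,T)|\le G_j:=\sum_{n\ge0}(2\|R_j\|)^{-n}|R_j|^{n+1}.$$
Put $G=T+\sum_j2^{-j}G_j/\|G_j\|$, so that $\|G\|\le2$. Take a strictly positive summable row vector $\pi_0$ and set $\pi=\sum_{n\ge0}3^{-n}\pi_0G^n$.

Then $\pi G\le3\pi$. So $G$ is bounded on $\ell^1(\pi)$ and on $\ell^\infty$, hence on $\ell^p(\pi)$. By domination, $T$ and every $R(z,T)$ are bounded on $\ell^p(\pi)$. The resolvent identities hold on the dense subspace $\ell^\infty$, so the spectrum on $\ell^p(\pi)$ is contained in $\sigma(T)$. The bounded eigenvectors give the reverse inclusion. ∎

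Note that $\ell^p(\pi)$ is isometrically lattice isomorphic to $\ell^p$.

### Proof of Theorem B

We may assume $\varepsilon<1$. Apply Proposition 4.1, with tolerance $\varepsilon/3$, to
$$A=\begin{pmatrix}\varepsilon/3&1-\varepsilon/3\\1-\varepsilon/3&\varepsilon/3\end{pmatrix},\qquad U=I,\qquad\Pi=0.$$
This gives the required matrix $T$. Since $T\mathbf 1=\mathbf 1$ and $T_{11}<1$, Lemma 4.2 gives the statement on $\ell^p$. ∎

## 5. Seeds near the unit circle

We will prove Theorem A by taking a direct sum of matrices from Proposition 4.1. This requires resolvent bounds that stay uniform as $\mu$ approaches $\Gamma$ tangentially. This section constructs suitable seeds.

Matrix-valued absolutely convergent Fourier series $X(\theta)=\sum X_ke^{ik\theta}$ of a fixed finite size form a Banach algebra under
$$\|X\|_{\mathcal W}=\Big\|\sum_k|X_k|\Big\|.$$
By Wiener's lemma, applied to determinants, the spectral radius of $X$ in this algebra is $\max_\theta r(X(\theta))$.

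A *walk* is a trigonometric polynomial $M(\theta)=\sum M_ke^{ik\theta}$ with finite matrices $M_k\ge0$, such that $M(0)\gg0$ is stochastic. On an interval about $0$, the matrix $M(\theta)$ has a simple eigenvalue $\lambda(\theta)$ with $\lambda(0)=1$ and spectral projection $P(\theta)$. Both are real-analytic, and
$$P(0)\gg0,\qquad|\lambda|\le1,\qquad\lambda(-\theta)=\overline{\lambda(\theta)},\qquad P(-\theta)=\overline{P(\theta)}.$$
Put $\psi=\log\lambda$ near $0$, with $\psi(0)=0$. Then $\psi'(0)$ is purely imaginary.

**Lemma 5.1.** *For every $\gamma>0$ there are walks $M^{(m)}$ and positive integers $k_j$ such that, for all $m$,*
$$|\psi_m'(0)-i|<\tfrac12,\qquad|\psi_m''(0)|<\gamma,\qquad\big\|(M^{(m)}-I)^{k_j}\big\|_{\mathcal W}<2^{-jk_j}\quad(1\le j\le m).\tag{5.1}$$

*Proof.* Start with the scalar walk $M^{(0)}(\theta)=e^{i\theta}$. Suppose $M=M^{(m)}$ has been constructed. Put $Q=M-I$ and $\eta=2^{-m-1}$.

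*Step 1: a localised majorant.* We construct a scalar function $J\in C^2(\mathbb R/2\pi\mathbb Z)$ with $J(0)>0$ and two further properties:

- $J$ is supported in an interval about $0$ on which $P$ is defined and $|\lambda-1|<\eta/4$;
- the Fourier coefficients of $W=JP$ satisfy $W_k\gg0$, $W_k\ge|Q_k|$ and $W_k=O(|k|^{-4})$.

Let $\chi$ be a smooth, real, even cutoff that equals $1$ near $0$ and is supported where $P$ is defined. The Fourier coefficients $P_l$ of $\chi P$ are real and rapidly decreasing, and they sum to $P(0)$. Put
$$g(\xi)=\Big(\frac{\sin\xi}\xi\Big)^4+\Big(\frac{\sin(\xi-1)}{\xi-1}\Big)^4.$$
Then $g(\xi)$ is comparable to $(1+|\xi|)^{-4}$, and $|g'|\le Cg$. So for $0<t\le1$ the quotient $g(t(k-l))/g(tk)$ is at most $C(1+|l|)^4$. For each fixed $l$ it tends to $1$ as $t\to0$, uniformly in $k$. Therefore
$$\frac1{g(tk)}\sum_lg(t(k-l))P_l\ \longrightarrow\ P(0)\gg0\qquad\text{uniformly in }k.$$

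Let $J(\theta)=a\sum_kg(tk)e^{ik\theta}$ with $a>0$. The Fourier transform of $g$ is supported in $[-4,4]$. By Poisson summation, $J$ is supported in $[-4t,4t]$ modulo $2\pi$. For small $t$, all the required properties except $W_k\ge|Q_k|$ hold. This last one holds for large $a$, since only finitely many $Q_k$ are nonzero. Fix this $J$.

*Step 2: the new walk.* Apply Lemma 3.1 and put
$$\tilde M=h\,[\,I+Q\otimes Z+W\otimes Y\,],\qquad h=(1+yJ(0))^{-1}.$$
The function $I+Q\otimes D=\bigoplus_i((1-d_i)I+d_iM)$ has nonnegative coefficients. The coefficients of $Q\otimes(Z-D)$ are dominated in modulus by those of $W\otimes Y$. So all $\tilde M_k\ge0$, and $\tilde M_k\gg0$ for large $|k|$. Since $Q(0)\mathbf 1=0$ and $P(0)\mathbf 1=\mathbf 1$, the matrix $\tilde M(0)\gg0$ is stochastic.

Now let $\delta\to0$. Three things happen.

(a) We have $\|\tilde M-I-Q\otimes D\|_{\mathcal W}\to0$, and $\|(Q\otimes D)^k\|_{\mathcal W}=\|Q^k\|_{\mathcal W}$ for all $k$. So the $m$ power inequalities in (5.1) persist.

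(b) Off the support of $J$, the spectrum of $\tilde M(\theta)$ is $\{h\}$, because $Z$ is nilpotent. On the support, the same is true of its restriction to $\ker P(\theta)\otimes\mathbb C^\Lambda$. On the range of $P(\theta)\otimes I$ it acts as
$$h\,[\,I+(\lambda(\theta)-1)Z+J(\theta)Y\,].\tag{5.2}$$
Hence $\max_\theta r(\tilde M(\theta)-I)\le\eta/2+o(1)$.

(c) By (5.2), the eigenvalue of $\tilde M(\theta)$ that equals $1$ at $\theta=0$ is
$$\tilde\lambda(\theta)=h\Big[1+J(\theta)\,\nu\Big(\frac{\lambda(\theta)-1}{J(\theta)}\Big)\Big].$$
Since $(\nu(0),\nu'(0),\nu''(0))\to(0,1,0)$, the first two derivatives of $\tilde\lambda$ at $0$ tend to those of $\lambda$. So the conditions on $\psi$ persist.

Fix a sufficiently small $\delta$. By (b), there is $k_{m+1}$ with $\|(\tilde M-I)^{k_{m+1}}\|_{\mathcal W}<\eta^{k_{m+1}}$.

Finally, move all coefficients of $\tilde M$ with $|k|>N$ to the index $0$. This gives walks with the same value at $0$, and they converge to $\tilde M$ in $\|\cdot\|_{\mathcal W}$ and in $C^2$ as $N\to\infty$. For large $N$ all the strict inequalities persist, and we obtain $M^{(m+1)}$. ∎

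Let $C_N$ be the cyclic permutation matrix of size $N$. Write $X[C_N]=\sum X_k\otimes C_N^k$. The map $X\mapsto X[C_N]$ is a contractive algebra homomorphism.

**Lemma 5.2.** *Let $M$ be a walk, and let $\theta$ lie in the open interval on which $\lambda$ and $P$ are defined. Let $\zeta^q=1$ and $0\le\rho<1$, and put $\mu=\rho\zeta\lambda(\theta)$. Then there are $N$, $A$ and $\Pi$ with*
$$\|A-M[C_N]\otimes C_q\|\le2(1-\rho),$$
*such that $(A,U,\Pi)$ is a seed for $\mu$ for every $U=I\otimes C_N^a\otimes C_q^b$ with $a,b\in\mathbb Z$.*

*Proof.* Let $\Theta_N(\xi)$ be the spectral projection of $C_N$ at an $N$-th root of unity $\xi$. Its entries have modulus $1/N$, and $\Theta_N(1)\gg0$. Choose $\theta_N\to\theta$ such that $\xi_N=e^{i\theta_N}\ne\pm1$ is an $N$-th root of unity. Put
$$G=M[C_N]\otimes C_q,\qquad P_*=P(0)\otimes\Theta_N(1)\otimes\Theta_q(1),\qquad\Pi=P(\theta_N)\otimes\Theta_N(\xi_N)\otimes\Theta_q(\zeta).$$
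These matrices commute with each other and with $U$. The matrices $G$ and $P_*\gg0$ are stochastic, and
$$\Pi P_*=\Pi\bar\Pi=0,\qquad G\Pi=\zeta\lambda(\theta_N)\Pi.$$
Also $|\Pi|\le CP_*$ with $C$ independent of $N$. Let $b_N=\mu-\rho\zeta\lambda(\theta_N)$, which tends to $0$, and set
$$A=\rho G+\big[(1-\rho)P_*+b_N\Pi+\overline{b_N\Pi}\,\big].$$
For large $N$ the bracket is $1-\rho$ times a strictly positive stochastic matrix. Since $A\Pi=\mu\Pi$, the claims follow. ∎

For the scalar walk $e^{i\theta}$, every real $\theta$ is allowed. Taking $q=1$ gives:

> **(S)** Every $\mu\in\mathbb D$ has a seed with $U=I$. It also has a seed with $U=C_N$ and $\|A-U\|\le2(1-|\mu|)$.

## 6. Completion of the proof of Theorem A

The implications (3) ⇒ (2) and (4) ⇒ (2) ⇒ (1) are trivial, and Section 2 proved (1) ⇒ (5). Assume (5). We prove (4) and (3).

**Step 1: choosing seeds.** We choose seeds $(A_\mu,U_\mu,\Pi_\mu)$ for all $\mu\in K\cap\mathbb D$, with $\sigma(U_\mu)\subset\Gamma$, such that the following holds.

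> **(R)** For each $z\notin K$, the resolvents $R\big(z,U_\mu+d(A_\mu-U_\mu)\big)$ exist and are uniformly bounded for $d\in[0,1]$ and $|\mu|$ sufficiently close to $1$.

If $\Gamma=\mathbb T$, use the second seed in (S). Then (R) follows from $\|R(z,U_\mu)\|\le|1-|z||^{-1}$ and $\|A_\mu-U_\mu\|\to0$.

Now let $\Gamma$ be finite. Apply Lemma 5.1 with $\gamma=c/10$, and fix $m$. If $\mu\in K\cap\mathbb D$ has modulus close to $1$, then $\mu=\zeta e^{-\tau+i\varphi}$ with $\zeta\in\Gamma$ and with $\tau>0$ and $\varphi$ small. By (P),
$$\tau\ge1-|\mu|\ge c|\mu-\zeta|^2\ge c\varphi^2/2.$$
By (5.1), for small $\varphi$ there is $\theta$ with $\operatorname{Im}\psi_m(\theta)=\varphi$ and $|\theta|\le2|\varphi|$. Taylor's formula gives
$$-\operatorname{Re}\psi_m(\theta)\le\gamma\theta^2\le\tfrac25c\varphi^2<\tau.$$
Hence $\mu=\rho\zeta\lambda_m(\theta)$ with $|\mu|\le\rho<1$.

Let $q$ be the order of $\zeta$. Lemma 5.2 gives a seed with $U=I\otimes I\otimes C_q$, so that $\sigma(U)\subset\Gamma$, and
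$$\big\|(A-U)-(M^{(m)}-I)[C_N]\otimes C_q\big\|\le2(1-|\mu|).$$
By (5.1), there is therefore $r_m<1$ such that every $\mu\in K$ with $r_m<|\mu|<1$ has a seed satisfying
$$\|(A-U)^{k_j}\|<2^{-jk_j}\qquad(1\le j\le m).\tag{6.1}$$
Arrange that $r_m\uparrow1$, and use these seeds for $r_m<|\mu|\le r_{m+1}$. For $|\mu|\le r_1$ use the first seed in (S).

To verify (R), fix $z\notin K$. Only finitely many $q$ occur, so $\|R(z,U_\mu)\|\le C$ for all $\mu$. Choose $j\ge1$ with $2^j>2C$. By (6.1) and $\|A_\mu-U_\mu\|\le2$, there is $C'$ such that $\|(A_\mu-U_\mu)^n\|\le C'2^{-jn}$ for all $n$ and all $|\mu|>r_j$. Since $A_\mu$ and $U_\mu$ commute, the uniformly convergent series
$$\sum_{n\ge0}d^n(A_\mu-U_\mu)^nR(z,U_\mu)^{n+1}$$
is the required resolvent. This proves (R).

**Step 2: local families.** Apply Proposition 4.1 to each seed with $\varepsilon=1-|\mu|$, and call the result $T_\mu$. Put
$$T_\mu(\xi)=T_\mu+(\xi-\mu)\Pi_\mu+\overline{(\xi-\mu)\Pi_\mu}.$$
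Its spectrum is $\sigma(U_\mu)\cup\{\xi,\bar\xi\}$, and $\xi$ has a bounded column eigenvector.

Recall that $T_\mu\gg0$, that $\Pi_\mu\mathbf 1=0$, and that $\Pi_\mu$ has finitely many nonzero entries. So there is an open disc $V_\mu\subset\mathbb D$ about $\mu$ such that, for $\xi\in V_\mu$, the matrix $T_\mu(\xi)$ is stochastic and within $1-|\mu|$ of $T_\mu$.

For fixed $\mu$ and $z\notin K$, the resolvents $R(z,T_\mu(\xi))$ are bounded uniformly in $\xi\in K\cap V_\mu$. Indeed, only the summands $\Pi_\mu/(z-\xi)$ and $\bar\Pi_\mu/(z-\bar\xi)$ depend on $\xi$, and $K$ is invariant under conjugation.

**Step 3: the direct sum.** For each $l\ge0$, cover the compact set
$$\{\xi\in K:\ 1-2^{-l}\le|\xi|\le1-2^{-l-1}\}$$
by finitely many discs $V_\mu$ centred in it. List all the centres as $\mu_1,\mu_2,\dots$. If the list is infinite, then $|\mu_n|\to1$. Choose a countable dense subset $F_n$ of $K\cap V_{\mu_n}$.

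Let $T$ be the direct sum of all the matrices $T_{\mu_n}(\xi)$ with $\xi\in F_n$, together with countably infinitely many copies of every $C_q$ with $\sigma(C_q)\subset\Gamma$. This is a countably infinite stochastic matrix. Its eigenvalues with bounded column eigenvectors include a dense subset of $K$. So $K\subset\sigma(T)$.

Let $z\notin K$. The resolvents at $z$ of the blocks $C_q$ are uniformly bounded. By Step 2, so are those of the blocks belonging to any fixed $n$. Finally, each block $T_{\mu_n}(\xi)$ is within $2(1-|\mu_n|)$ of a direct sum of matrices $U_{\mu_n}+d(A_{\mu_n}-U_{\mu_n})$. By (R) and a Neumann series, the resolvents of all blocks with large $n$ are uniformly bounded too. Hence $z\notin\sigma(T)$.

Thus $\sigma(T)=K$, which is (4). Lemma 4.2 gives (3). ∎
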